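\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\title[Incompressible hypoelasticity and Oldroyd fluids]{Global existence of small solutions for\\ incompressible hypoelasticity\\ and Oldroyd fluids in 3D}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\rr}{\mathbb R}
\newcommand{\bA}{\mathbb A}
\newcommand{\bP}{\mathbb P}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\nm}[2]{\|#1\|_{L^{#2}}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
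\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\hZ}{\widehat Z}
\newcommand{\omt}{\widetilde\Omega}
\allowdisplaybreaks

\begin{document}

\begin{abstract}
Incompressible isotropic hypoelastic materials with major symmetry have global smooth motions in $\rr^3$ for small localized data. The smallness condition is uniform with respect to viscosity, stress relaxation, and stress diffusion, all of which may vanish. This covers the Oldroyd system with an arbitrary slip parameter.
\end{abstract}
\maketitle

\section{Introduction}

We prove that the rest state in $\rr^3$ is globally stable for incompressible materials whose stress obeys a rate equation, with or without dissipation. The velocity $v$, the symmetric extra stress $\tau$, and the pressure $\pi$ satisfy
\begin{align}
\label{PDE1}
&\partial_tv+v\cdot\nabla v+\nabla\pi-\nabla\cdot\tau=\nu\Delta v,\qquad \nabla\cdot v=0,\\
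\label{PDE2}
&\partial_t\tau+v\cdot\nabla\tau+\tau W-W\tau-\bA(\tau)D=-\lambda\tau+\kappa\Delta\tau,
\end{align}
where $D$ and $W$ are the symmetric and antisymmetric parts of $\nabla v$. The stiffness $\bA(\tau)$ is a linear map from traceless symmetric matrices to symmetric matrices, depending smoothly on $\tau$. We assume that it is isotropic, with unit shear modulus,
\begin{equation}\label{Iso}
\bA(R\tau R^\top)(RDR^\top)=R(\bA(\tau)D)R^\top\quad\text{for } R\in{\rm SO}(3),\qquad \bA(0)D=2D,
\end{equation}
and that it has the major symmetry
\begin{equation}\label{Maj}
\bA(\tau)D:D'=\bA(\tau)D':D\quad\text{for traceless symmetric } D,D'.
\end{equation}
The principal example is
\begin{equation}\label{JS}
\bA(\tau)D=2D+a(D\tau+\tau D),\qquad a\in\rr,
\end{equation}
which gives the Oldroyd, or Johnson--Segalman, model with slip parameter $a$, see \cite{JS}. There $\nu^{-1}$ and $\lambda^{-1}$ play the roles of the Reynolds and Weissenberg numbers. Our smallness condition \eqref{Data} is the same for all $\nu,\lambda,\kappa\in[0,1]$. The case $\nu=\lambda=\kappa=0$ is Truesdell's hypoelasticity \cite{Tr}, and $a=0$ is the Zaremba--Jaumann law.

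For \eqref{JS} with general $a$, the global results known to us all rest on a fixed amount of dissipation. The theory for $\nu,\lambda>0$ goes back to \cite{GS}, see also \cite{CM}, \cite{LM}. Zhu \cite{Zhu} showed that $\nu>0$ alone is enough. The case $\nu=0$ and $\lambda,\kappa>0$ was treated in \cite{ER}, \cite{EL}. With the stress diffusion held fixed, uniformity in $\nu$ was obtained in \cite{CWZZ} and uniformity in $\lambda$ in \cite{CLYY}; see \cite{LLY} for recent work. When $\nu=\kappa=0$, the usual energy estimate loses a derivative. Zi \cite{Zi} reached this case for analytic data, with $\lambda>0$ fixed. Local existence for incompressible hypoelastic materials is due to Renardy \cite{Re}. The theorem below requires neither dissipation nor analyticity. In exchange, the data must be localized and, in comparison with the parabolic theory, quite smooth.

More is known when the material is elastic. If $a=1$ and $\lambda=\kappa=0$, then \eqref{PDE2} is solved by the Hookean stress $\mathsf F\mathsf F^\top-I$, where $\mathsf F$ is the deformation gradient. Global small solutions in incompressible elastodynamics were constructed by Ebin \cite{Eb} and by Sideris and Thomases \cite{ST1}, \cite{ST2}, and uniformly in $\nu$ in \cite{Ke}, \cite{JKS}. For two dimensions, see \cite{Lei}, \cite{CLLM}. These proofs use a stored energy and the constraints satisfied by $\mathsf F$. A hypoelastic stress is in general not a function of the deformation \cite{Be}, and no such structure is available.

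Our proof is an energy argument with the generators of translations, rotations, and scaling, as in \cite{KS}. The stress splits into a part $Y$, carried by shear waves, and an equilibrium part $\sigma$, which need not decay at all. Any error term with coefficient $\nabla\sigma$ therefore threatens exponential growth. In Section \ref{LinSec} we construct a nonlocal energy which recovers the lost derivative and in which such terms cancel exactly. The reason is that $\sigma$ is orthogonal to the gradient of the Lie bracket of any two divergence free fields. This is analogous to the symmetry of the force operator at a magnetostatic equilibrium \cite{BFKK}.

The remaining difficulty is to obtain decay uniformly in three parameters. The commutators of the scaling operator with the dissipative terms are of lower order and are absorbed inductively, as in \cite{Ke}, \cite{JKS}. In place of a localized energy estimate, we use the scaling operator to solve the constitutive equation for the velocity, see \eqref{Split}, and to show that the dissipation rate is $O(t^{-1})$ at every time. The leading part of the velocity turns out to be $-Yx/t$, and its interactions with the shear waves satisfy a null condition, by isotropy and incompressibility. The results are stated in Section \ref{MainSec}, after some notation.

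\section{Notation}

We write $r=|x|$, $\omega=x/r$, $\jb{t}=(1+t^2)^{1/2}$, $(\nabla v)_{ij}=\partial_jv_i$, and $(\nabla\cdot\tau)_i=\partial_j\tau_{ij}$, with summation over repeated indices. The $L^2$ inner product is $\ip{\cdot}{\cdot}$, and $\bP$ is the Leray projection. On matrix fields, define
\[
\Phi=\Delta^{-1}\bP\nabla\cdot\,,\qquad \Pi=\nabla\Phi.
\]
Then $\Phi:L^2\to L^6$, and $\Pi$ is the orthogonal projection of $L^2$ onto the gradients of divergence free fields. If $\nabla\cdot w=0$, then $\Phi\nabla w=w$ and $\Phi(\nabla w)^\top=0$. To a symmetric field $\tau$ we associate
\begin{equation}\label{Decomp}
\phi=\Phi\tau,\qquad Y=\Pi\tau=\nabla\phi,\qquad \sigma=\tau-Y-Y^\top.
\end{equation}
Thus $\Pi\sigma=0$, which says that $\nabla\cdot\sigma$ is a gradient, and $\nm{\tau}{2}^2=\nm{\sigma}{2}^2+2\nm{Y}{2}^2$.

Let $\Omega=x\wedge\nabla$, so that
\begin{equation}\label{Grad}
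\nabla=\omega\partial_r-r^{-1}\omega\wedge\Omega.
\end{equation}
The generators of the actions $v\mapsto R^\top v(Rx)$ and $\tau\mapsto R^\top\tau(Rx)R$ of ${\rm SO}(3)$ are denoted by $\omt_j$. They differ from $\Omega_j$ by constant linear maps. Put $S=t\partial_t+x\cdot\nabla$. By $Z^\alpha$ we mean a word of length $|\alpha|$ in the operators $\partial_j,\omt_j,S$, and $\hZ^\alpha$ is the same word with $S+1$ in place of $S$. We set
\[
u^\alpha=Z^\alpha u,\qquad \|u\|_{k,p}=\sum_{|\alpha|\le k}\nm{u^\alpha}{p},\qquad \|u\|_k=\|u\|_{k,2}.
\]
The symbol $u^{<\alpha}$ stands for a linear combination of the $u^\beta$, $|\beta|<|\alpha|$, with numerical coefficients which may vary from one occurrence to the next.

The data space $X^N$ consists of the time independent pairs $U_0=(v_0,\tau_0)$ with $\nabla\cdot v_0=0$, $\tau_0=\tau_0^\top$, and $\|U_0\|_N<\infty$. For $U=(v,\tau)$, define
\begin{gather*}
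d[U]=\nu\nm{\nabla v}{2}^2+\lambda\nm{\tau}{2}^2+\kappa\nm{\nabla\tau}{2}^2,\\
E_k=\sum_{|\alpha|\le k}\nm{U^\alpha}{2}^2,\qquad \cD_k=\sum_{|\alpha|\le k}d[U^\alpha],\qquad
\cE_k(t)=\sup_{[0,t]}E_k+\int_0^t\cD_k\,ds,
\end{gather*}
with $\cD_{-1}=0$. Finally, let
\[
M=\lambda-\kappa\Delta,\qquad\varrho=(\lambda+\kappa)^{1/2}.
\]
Constants, including those implied by $\lesssim$ and $O(\cdot)$, depend only on $\bA$ and $N$ unless otherwise indicated. They never depend on $\nu,\lambda,\kappa\in[0,1]$.

\section{Main results}\label{MainSec}

\begin{theorem}\label{Main}
Assume \eqref{Iso}, \eqref{Maj}, and let $N\ge24$. There are constants $\eps_*,C>0$ such that for all $\nu,\lambda,\kappa\in[0,1]$ and all $U_0\in X^N$ with
\begin{equation}\label{Data}
\eps_0:=\|U_0\|_N\le\eps_*,
\end{equation}
the system \eqref{PDE1}, \eqref{PDE2} has a solution
\[
U=(v,\tau)\in C([0,\infty);H^{N-1})\cap C^1([0,\infty);H^{N-3}),\qquad U(0)=U_0.
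\]
It is unique in $C([0,T];H^3)$ for every $T>0$, and it satisfies
\begin{gather}
\label{Bounds}
\|U(t)\|_{H^{N-7}}\le C\eps_0,\qquad \|U(t)\|_{H^N}\le C\eps_0\jb{t}^{C\eps_0},\\
\label{Decay}
\nm{\nabla v(t)}{\infty}+\nm{Y(t)}{\infty}\le C\eps_0\jb{t}^{-1},\qquad \nm{v(t)}{\infty}\le C\eps_0\jb{t}^{-2/3}.
\end{gather}
\end{theorem}

\begin{proof}[Outline of Proof]
We first take $\nu,\kappa>0$, so that the system is semilinear parabolic. Assuming that $\cE_{N-7}$ is small, we show in Proposition \ref{High} that $\cE_N$ grows slowly, and we improve the assumption in Proposition \ref{Low}. The remaining values of the parameters are reached by a limit in Section \ref{EndSec}, where the next two corollaries are also proved.
\end{proof}

The three kinds of dissipation can be removed in any order, or all at once.

\begin{corollary}\label{Limit}
Fix $U_0$ as in Theorem \ref{Main}, and let $(\nu_n,\lambda_n,\kappa_n)\to(\nu,\lambda,\kappa)$ in $[0,1]^3$. The corresponding solutions satisfy $U_n\to U$ in $C([0,T];H^{N-1})$ for every $T$, and
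\[
\sup_{t\ge0}\|v_n(t)-v(t)\|_{W^{1,\infty}}\to0.
\]
\end{corollary}

In the absence of relaxation and diffusion, the material comes to rest with a residual stress.

\begin{corollary}\label{Residual}
If $\lambda=\kappa=0$, there is a symmetric field $\tau_\infty\in L^2\cap L^\infty$ with $\Pi\tau_\infty=0$ such that
\[
\nm{\tau(t)-\tau_\infty}{\infty}\lesssim\eps_0\jb{t}^{-1/7},\qquad \nm{\tau_\infty-\sigma(0)}{\infty}\lesssim\eps_0^2.
\]
\end{corollary}

We remark that without \eqref{Maj} the system can fail to be hyperbolic at arbitrarily small stresses. Take $\nu=\lambda=\kappa=0$ and
\[
\bA(\tau)D=2D+D\tau+\tau D+\operatorname{tr}(\tau^2D)\,\tau-\operatorname{tr}(\tau D)\,\tau^2.
\]
At a constant stress $\tau$, the squared speeds of shear waves in a unit direction $n$ are the eigenvalues of $(1+n\cdot\tau n)I+p_1\otimes p_2-p_2\otimes p_1$ on $n^\perp$, where $p_j$ is the projection of $\tau^jn$ to $n^\perp$. They are not real if $n,\tau n,\tau^2n$ are linearly independent.

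\section{Commutation}

For a traceless matrix $L$ with symmetric part $D_L$ and antisymmetric part $W_L$, and for a divergence free field $u$, define
\[
B(\tau)L=W_L\tau-\tau W_L+(\bA(\tau)-\bA(0))D_L,\qquad \cN(u)=B(\tau)\nabla u-u\cdot\nabla\tau.
\]
Note that $B(0)=0$. The system becomes
\begin{align}
\label{Eqv}
&\partial_tv-\nu\Delta v-\nabla\cdot Y=f:=-\bP(v\cdot\nabla v),\\
\label{Eqtau}
&\partial_t\tau+M\tau-\nabla v-\nabla v^\top=F:=\cN(v).
\end{align}
By \eqref{Decomp}, the second equation splits into
\begin{align}
\label{Eqphi}
&\partial_t\phi+M\phi-v=\Phi F,\\
\label{Eqsigma}
&\partial_t\sigma+M\sigma=F-\Pi F-(\Pi F)^\top.
\end{align}
We call a solution on $[0,T)$ \emph{regular} if $U^\alpha\in C^1([0,T);H^s)$ for all $\alpha$ and $s$.

\begin{lemma}\label{Comm}
A regular solution satisfies $\nabla\cdot v^\alpha=0$, $Y^\alpha=\Pi\tau^\alpha$, $\Pi\sigma^\alpha=0$, and
\begin{align}
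\label{Commv}
&\partial_tv^\alpha-\nu\Delta v^\alpha-\nabla\cdot Y^\alpha=-\bP\hZ^\alpha(v\cdot\nabla v)+\nu\Delta v^{<\alpha},\\
\label{Commtau}
&\partial_t\tau^\alpha+M\tau^\alpha-\nabla v^\alpha-(\nabla v^\alpha)^\top=\hZ^\alpha F+\lambda\tau^{<\alpha}+\kappa\Delta\tau^{<\alpha}.
\end{align}
Moreover, with sums over the splittings of $\alpha$ into complementary subwords $\beta,\gamma$,
\begin{equation}\label{Leib}
\hZ^\alpha(v\cdot\nabla u)=\sum v^\beta\cdot\nabla u^\gamma,\qquad
\hZ^\alpha\cN(u)=\sum\big[(Z^\beta B(\tau))\nabla u^\gamma-u^\beta\cdot\nabla\tau^\gamma\big].
\end{equation}
\end{lemma}

\begin{proof}
We have $\partial_tZ^\alpha=\hZ^\alpha\partial_t$, $\nabla Z^\alpha=\hZ^\alpha\nabla$, and $(S+1)\Delta=\Delta(S-1)$. The operators $\bP$ and $\Pi$ commute with translations, rotations, and dilations. The formulas \eqref{Leib} are the Leibniz rule, with $B(\tau)$ regarded as a tensor field.
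\end{proof}

In the same way, $Z^\alpha\Phi=\Phi\hZ^\alpha$ and $Z^\alpha\nabla\Delta^{-1}=\nabla\Delta^{-1}\hZ^\alpha$. So potentials such as $\phi^\alpha$ belong to $L^6$. We also note that $\|\nabla u\|_{k,p}$ is comparable to $\sum_{|\alpha|\le k}\nm{\nabla u^\alpha}{p}$.

\begin{lemma}\label{Local}
Let $\nu,\kappa>0$ and $U_0\in\bigcap_kX^k$. There is a regular solution on a maximal interval $[0,T^*)$, and $T^*=\infty$ if its $H^2$ norm remains bounded. Every $U_0\in X^N$ is the $L^2$ limit of data $U_{0,n}\in\bigcap_kX^k$ with $\|U_{0,n}\|_N\le2\|U_0\|_N$.
\end{lemma}

\begin{proof}
The system consists of heat equations perturbed by a smooth map from $H^2$ to $H^1$ which is Lipschitz on bounded sets. Thus, it has a unique maximal solution, with the stated continuation property, lying in $\mathcal X_T=L^2(0,T;H^3)\cap H^1(0,T;H^1)$ for $T<T^*$. By the implicit function theorem, $U\in\mathcal X_T$ depends smoothly on $U_0\in H^2$ and on $\nu,\kappa>0$, $\lambda\in\rr$.

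We now use the parameter trick of \cite{An}. For $g=(\rho,R,y)$ near the identity in the group of similarities of $\rr^3$,
\[
U_g(t,x)=(R^\top v,R^\top\tau R)(\rho t,\rho Rx+y)
\]
solves the system with parameters $(\nu/\rho,\rho\lambda,\kappa/\rho)$. Its data depend smoothly on $g$ in $H^2$. Hence $g\mapsto U_g\in\mathcal X_T$ is smooth, and $U^\alpha\in\mathcal X_T\subset C([0,T];H^2)$ for all $\alpha$. Regularity in time follows from the differentiated equations.

For the last statement, take $U_{0,n}=\int\chi_n(g)(U_0)_g\,dg$, where $\chi_n$ is a smooth approximate identity on the group.
\end{proof}

\section{Basic Inequalities}

For functions in $L^6(\rr^3)$, we shall use the Sobolev and Gagliardo--Nirenberg inequalities
\begin{equation}\label{Sob}
\begin{gathered}
\nm{u}{6}\lesssim\nm{\nabla u}{2},\qquad \nm{u}{12}\lesssim\nm{\nabla u}{12/5},\\
\nm{u}{\infty}+\nm{\nabla u}{3}\lesssim\min\big\{\|\nabla u\|_{H^1},\ \nm{\nabla u}{2}^{2/3}\nm{\nabla u}{\infty}^{1/3}\big\}.
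\end{gathered}
\end{equation}
The weighted bounds which follow are of a familiar type, see \cite{KS}. For \eqref{Radial}, compare \cite[Section 5]{JKS}.

\begin{lemma}\label{Weighted}
Whenever the right-hand sides are finite,
\begin{align}
\label{W1}
&\jb{r}|u|\lesssim\|u\|_3,\\
\label{W2}
&r^{3/2}|u|\lesssim\sum_{|\beta|\le2}\big(\nm{\Omega^\beta u}{2}+\nm{r\partial_r\Omega^\beta u}{2}\big),\\
\label{Radial}
&r^{3/2}|\omega\cdot u|\lesssim\|u\|_3,\quad\text{if }\nabla\cdot u=0.
\end{align}
If $G=\Pi G$, then there is a vector field $c$ such that
\begin{equation}\label{Shear}
c\cdot\omega=0,\qquad|c|\le|G|,\qquad r^{3/2}|G-c\otimes\omega|\lesssim\|G\|_3.
\end{equation}
\end{lemma}

\begin{proof}
Along almost every ray,
\[
r^2|u|^2\le2\int_0^\infty|u||\partial_su|\,s^2ds,\qquad r^3|u|^2\le\int_0^\infty\big(3|u|^2+2|u||s\partial_su|\big)s^2ds.
\]
Apply this to $\Omega^\beta u$, $|\beta|\le2$, integrate over the sphere, and use $H^2(\mathbb S^2)\subset L^\infty$. This gives \eqref{W2} and, together with $H^2(\rr^3)\subset L^\infty$, also \eqref{W1}.

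If $\nabla\cdot u=0$, then $|r\partial_r(\omega\cdot u)|\lesssim|\Omega u|$ by \eqref{Grad}. Since $\Omega_j(\omega\cdot u)=\omega\cdot\omt_ju$ and $\omt_ju$ is divergence free, \eqref{Radial} follows from \eqref{W2}.

Let $G=\nabla\chi$ and $g=r^{-1}\Omega_j\chi_i$. For $|\beta|\le2$, both $\Omega^\beta g$ and $r\partial_r\Omega^\beta g$ are bounded pointwise by $\sum_{|\gamma|\le3}|\nabla\Omega^\gamma\chi_i|$. So \eqref{W2} and \eqref{Grad} give $r^{3/2}|G-G\omega\otimes\omega|\lesssim\|G\|_3$. Since $\operatorname{tr}G=0$, the same bound holds for $\omega\cdot G\omega$. Take $c=G\omega-(\omega\cdot G\omega)\omega$.
\end{proof}

The scaling operator converts the time integrability of the dissipation into decay.

\begin{lemma}\label{DissLemma}
A regular solution satisfies $\jb{t}\cD_k(t)\lesssim\cE_{k+1}(t)$. Consequently,
\begin{equation}\label{Rdef}
R_k:=\jb{t}^{-1}E_k^{1/2}+\jb{t}^{-1/2}\cD_k^{1/2}\lesssim\jb{t}^{-1}\cE_{k+1}^{1/2}.
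\end{equation}
\end{lemma}

\begin{proof}
From $t\partial_t=S-x\cdot\nabla$ we get
\begin{equation}\label{Scale}
t\frac{d}{dt}\nm{u}{2}^2=2\ip{Su}{u}+3\nm{u}{2}^2.
\end{equation}
Applied to $\nabla v^\alpha$, $\tau^\alpha$, and $\nabla\tau^\alpha$, this shows that $(t\cD_k)'\lesssim\cD_{k+1}$. Integrate, and use $\cD_k\lesssim E_{k+1}$ for $t\le1$.
\end{proof}

Finally, we recall Calder\'on's commutator theorem \cite{Ca}. If $A$ is a Fourier multiplier whose symbol is homogeneous of degree zero and smooth away from the origin, and $v$ is Lipschitz, then
\begin{equation}\label{Cald}
\|[v\cdot\nabla,A]\|_{L^2\to L^2}\le C_A\nm{\nabla v}{\infty}.
\end{equation}

\section{Estimates for the Linearized System}\label{LinSec}

Throughout this section, $(v,\tau)\in C([0,T];H^3)\cap C^1([0,T];H^2)$ is given, with $\nabla\cdot v=0$, $\tau$ symmetric, and $\|\tau\|_{H^2}$ sufficiently small. Write $D_t=\partial_t+v\cdot\nabla$. We consider solutions $(w,\theta)\in C([0,T];H^2)\cap C^1([0,T];L^2)$ of
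\begin{align}
\label{Lin1}
&\bP D_tw-\nu\Delta w-\bP\nabla\cdot\theta=f_1+\nu\Delta w_1,\qquad\nabla\cdot w=0,\\
\label{Lin2}
&D_t\theta+M\theta-\nabla w-\nabla w^\top-\cN(w)=F_1+\lambda\theta_1+\kappa\Delta\theta_2.
\end{align}
Define an operator on matrix fields by
\[
\cB G=B(\tau)\Pi G-(\Phi G)\cdot\nabla\sigma.
\]
Then $\cB=\cB\Pi$, and its norm on $L^2$ is $O(\nm{\tau}{\infty}+\nm{\nabla\sigma}{3})=O(\|\tau\|_{H^2})$. The point of the next lemma is that $\sigma$ is absent from the right-hand side.

\begin{lemma}\label{Sym}
If $G=\Pi G\in H^1$, $w\in H^2$, and $\nabla\cdot w=0$, then
\[
|\ip{\cB G}{\nabla w}-\ip{\cB\nabla w}{G}|\lesssim\nm{\nabla Y}{\infty}\nm{G}{2}\nm{w}{2}.
\]
\end{lemma}

\begin{proof}
Let $\chi=\Phi G$, so that $G=\nabla\chi$. We have
\[
B(\tau)L=\tau L^\top+L\tau+\big[(\bA(\tau)-\bA(0))D_L-D_L\tau-\tau D_L\big].
\]
By \eqref{Maj} and the symmetry of $\tau$, the second term and the bracket define symmetric bilinear forms on traceless matrices. Therefore, the difference to be estimated equals
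\begin{equation}\label{Anti}
\ip{\tau}{q}-\ip{\chi\cdot\nabla\sigma}{\nabla w}+\ip{w\cdot\nabla\sigma}{\nabla\chi},\qquad q_{ik}=\partial_k\chi_j\partial_jw_i-\partial_kw_j\partial_j\chi_i.
\end{equation}
The Lie bracket $u=\chi\cdot\nabla w-w\cdot\nabla\chi\in H^1$ is divergence free, and
\[
\nabla u=q+(\chi\cdot\nabla)\nabla w-(w\cdot\nabla)\nabla\chi.
\]
After integration by parts, \eqref{Anti} becomes $\ip{\sigma}{\nabla u}+\ip{Y+Y^\top}{q}$. The first term vanishes, because $\Pi\sigma=0$. In the second, we integrate by parts using
\[
q_{ik}=\partial_j(w_i\partial_k\chi_j+w_j\partial_k\chi_i)-\partial_k(w_j\partial_j\chi_i).\qedhere
\]
\end{proof}

\begin{prop}\label{LinProp}
Set
\begin{multline}\label{mu}
\mu=\nm{\nabla v}{\infty}+\nm{\nabla Y}{\infty}+\nm{\partial_t\tau}{\infty}+\nm{\nabla\partial_t\sigma}{3}\\
+\nm{v}{\infty}\|\nabla\tau\|_{H^2}+\kappa\|\nabla\tau\|_{H^2}^2.
\end{multline}
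There are a constant $c>0$ and a time dependent quadratic form $e=e[w,\theta]$, comparable to $\nm{w}{2}^2+\nm{\theta}{2}^2$, such that solutions of \eqref{Lin1}, \eqref{Lin2} satisfy
\begin{multline*}
e'+c\,d[w,\theta]\lesssim\mu e+\big(\nm{f_1}{2}+\nm{F_1}{2}\big)e^{1/2}\\
+\nu\nm{\nabla w_1}{2}^2+\lambda\nm{\theta_1}{2}^2+\kappa\nm{\nabla\theta_2}{2}^2.
\end{multline*}
\end{prop}

\begin{proof}
On $L^2(\rr^3;\rr^{3\times3})$, define
\[
\cL G=\Pi G+(\Pi G)^\top+\cB G,\qquad\cK=I+\Pi\cB,\qquad\cJ=\cK^{-1}\Pi.
\]
The operator $\cK$ is close to the identity and commutes with $\Pi$. Since $\Pi\cL=\cK\Pi$ and $\cL\Pi=\cL$, we have
\begin{equation}\label{Alg}
\cJ\cL=\Pi,\qquad(I-\cL\cJ)\cL=0.
\end{equation}
Introduce the self-adjoint operator and the energy
\[
\cH=\tfrac12\cJ^*(\cK+\cK^*)\cJ+(I-\cL\cJ)^*(I-\cL\cJ),\qquad e=\nm{w}{2}^2+\ip{\cH\theta}{\theta}.
\]
Because $\theta=\cL\cJ\theta+(I-\cL\cJ)\theta$, the form $\ip{\cH\theta}{\theta}$ is comparable to $\nm{\theta}{2}^2$.

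We claim that, in the operator norm on $L^2$,
\begin{equation}\label{HComm}
\|[\partial_j,\cH]\|\lesssim\|\nabla\tau\|_{H^2},\qquad\|[D_t,\cH]\|\lesssim\mu.
\end{equation}
For uniformly bounded operators, such bounds are preserved under sums and products. They pass to adjoints, since $\partial_j$ and $v\cdot\nabla$ are antisymmetric, and from $\Pi\cB$ to $\cK^{-1}$, by the Neumann series. They hold for $\Pi$ by \eqref{Cald}, and for multiplication by $B(\tau)$ because $\nm{D_t\tau}{\infty}\lesssim\mu$. This leaves the operator $\mathcal TG=(\Phi G)\cdot\nabla\sigma$, for which
\begin{align*}
[\partial_j,\mathcal T]G&=(\Phi G)\cdot\nabla\partial_j\sigma,\\
[D_t,\mathcal T]G&=(\Phi G)\cdot D_t\nabla\sigma+\big(v\cdot\nabla\Phi G-\Phi\partial_j(v_jG)\big)\cdot\nabla\sigma.
\end{align*}
Now $\nm{\Phi G}{6}\lesssim\nm{G}{2}$, the operators $\partial_j\Phi$ are bounded on $L^2$, and $\nm{\nabla^2\sigma}{3}+\nm{\nabla\sigma}{\infty}\lesssim\|\nabla\tau\|_{H^2}$. This proves \eqref{HComm}.

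Next, we have
\[
\tfrac12e'=\ip{w}{\bP D_tw}+\ip{\cH\theta}{D_t\theta}+\tfrac12\ip{[D_t,\cH]\theta}{\theta},
\]
and the last term is $O(\mu e)$. In \eqref{Lin2}, write
\[
\nabla w+\nabla w^\top+\cN(w)=\cL\nabla w-w\cdot\nabla(Y+Y^\top).
\]
The second term on the right also contributes $O(\mu e)$. Let $G=\cJ\theta$, so that $G=\Pi G\in H^1$ and $\Pi\theta=\cK G$. By \eqref{Alg}, the principal terms add up to
\begin{align*}
\ip{w}{\nabla\cdot\theta}+\ip{\cH\theta}{\cL\nabla w}
&=-\ip{\cK G}{\nabla w}+\tfrac12\ip{(\cK+\cK^*)G}{\nabla w}\\
&=\tfrac12\big(\ip{\cB\nabla w}{G}-\ip{\cB G}{\nabla w}\big).
\end{align*}
This is $O(\mu e)$, by Lemma \ref{Sym}.

For the stress diffusion, \eqref{HComm} and Young's inequality give
\begin{align*}
\kappa\ip{\cH\theta}{\Delta(\theta+\theta_2)}&=-\kappa\ip{\cH\partial_j\theta+[\partial_j,\cH]\theta}{\partial_j(\theta+\theta_2)}\\
&\le-c\kappa\nm{\nabla\theta}{2}^2+C\kappa\nm{\nabla\theta_2}{2}^2+C\mu e.
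\end{align*}
The terms containing $\nu$ and $\lambda$ are handled in the same way, with no commutator, and those containing $f_1$ and $F_1$ by the Cauchy--Schwarz inequality.
\end{proof}

\section{Decay Estimates}\label{DecaySec}

Let $K=N-7$ and $m=[N/2]$. Since $N\ge24$, we have $m+5\le K$. In Sections \ref{DecaySec}--\ref{LowSec}, $U$ is a regular solution on $[0,T)$ such that
\begin{equation}\label{Boot}
E_N(0)\le\eps^2\quad\text{and}\quad\cE_K(t)\le\eps^2,\quad0\le t<T,
\end{equation}
with $\eps$ sufficiently small. By the chain rule and the Sobolev lemma,
\begin{equation}\label{Chain}
|Z^\beta B(\tau)|\lesssim\sum_{|\gamma|\le|\beta|}|\tau^\gamma|,\qquad|\beta|\le N.
\end{equation}

For $t\ge1$, substitution of $\partial_t=t^{-1}(S-x\cdot\nabla)$ into \eqref{Eqphi} expresses the velocity as a sum of three divergence free fields:
\begin{equation}\label{Split}
v=V+z+b,\qquad V=-t^{-1}Yx,\quad z=t^{-1}S\phi-\Phi F,\quad b=M\phi.
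\end{equation}
Since $Y^\gamma$ is a gradient, $\nabla(Y^\gamma x)=r\partial_rY^\gamma+Y^\gamma$. It follows that
\begin{equation}\label{Vform}
|V^\gamma+t^{-1}Y^\gamma x|+|\nabla V^\gamma+t^{-1}r\partial_rY^\gamma|\lesssim t^{-1}\sum_{|\beta|\le|\gamma|}|Y^\beta|.
\end{equation}
The other two fields are controlled through their gradients,
\begin{equation}\label{zb}
\nabla z=t^{-1}(S+1)Y-\Pi F,\qquad\nabla b=MY.
\end{equation}
Directly from the definition of $\cD_k$, we have
\begin{equation}\label{bDiss}
\|\nabla b\|_{k-1}\lesssim\varrho\,\cD_k^{1/2},\qquad\varrho\|\nabla\tau\|_{k-1}\lesssim\cD_k^{1/2}.
\end{equation}
Thus a product of $b$ with $\tau$ is quadratic in the dissipation.

The nonlinear terms will be measured by
\[
\cP_k=\sum_{\substack{|\beta|+|\gamma|\le k\\|\beta|,|\gamma|\le k-1}}\Big(\nm{\,|v^\beta||\nabla\tau^\gamma|\,}{2}+\nm{\,|U^\beta||\nabla v^\gamma|\,}{2}\Big).
\]
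By \eqref{Leib} and \eqref{Chain}, $\|F\|_{k-1}+\|f\|_{k-1}\lesssim\cP_k$.

\begin{prop}\label{Prod}
For $1\le k\le N$, we have $\cP_k\lesssim\eps R_k$. If $t\ge1$, then also $\|\nabla z\|_{k-1}\lesssim R_k$.
\end{prop}

\begin{proof}
In each term of $\cP_k$, either $|\beta|\le m$ or $|\gamma|\le m$. For $t\le1$, the Sobolev lemma gives $\cP_k\lesssim\eps E_k^{1/2}$, as required. Let $t\ge1$, and put $\cZ_k=\|\nabla z\|_{k-1}$. By \eqref{zb},
\begin{equation}\label{ZP}
\cZ_k\lesssim t^{-1}E_k^{1/2}+\cP_k.
\end{equation}
For $\beta,\gamma$ as in $\cP_k$, H\"older's inequality with exponents $(\infty,2)$ or $(6,3)$ and \eqref{Sob} give
\begin{equation}\label{Bilin}
\nm{\,|u_1^\beta||\nabla u_2^\gamma|\,}{2}\lesssim\|\nabla u_1\|_{m+1}\|\nabla u_2\|_{k-1}+\|\nabla u_1\|_{k-1}\|\nabla u_2\|_{m+1}.
\end{equation}
We insert \eqref{Split} into $\cP_k$. This produces the pairs $(u_1,u_2)$ listed below.

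For $(V,\tau)$ and $(U,V)$, use \eqref{Vform} and apply \eqref{W1} to a factor whose index has length at most $m$. The result is $t^{-1}E_{m+4}^{1/2}E_k^{1/2}\lesssim\eps R_k$.

For $(z,\tau)$ and $(U,z)$, \eqref{Bilin} gives $\cZ_{m+2}E_k^{1/2}+\eps\cZ_k$.

For $(b,\tau)$ and $(\tau,b)$, \eqref{Bilin}, \eqref{bDiss}, and Lemma \ref{DissLemma} give $\cD_{m+2}^{1/2}\cD_k^{1/2}\lesssim\eps R_k$.

In the last pair, $(v,b)$, we split $v$ once more. For $(V,b)$, \eqref{W1} gives
\[
t^{-1}\big(E_{m+3}^{1/2}\|\nabla b\|_{k-1}+E_k^{1/2}\|\nabla b\|_{m+3}\big)\lesssim\eps R_k,
\]
since $\|\nabla b\|_{m+3}\lesssim E_{m+5}^{1/2}$. For $(z+b,b)$, \eqref{Bilin} gives $\cZ_{m+2}\cD_k^{1/2}+\eps\cZ_k+\eps R_k$.

Altogether,
\begin{equation}\label{PZ}
\cP_k\lesssim\eps R_k+\eps\cZ_k+\cZ_{m+2}\big(E_k^{1/2}+\cD_k^{1/2}\big).
\end{equation}
When $k=m+2$, the last term is $O(\eps\cZ_{m+2})$. So \eqref{ZP}, \eqref{PZ}, and \eqref{Rdef} imply $\cZ_{m+2}\lesssim R_{m+2}\lesssim\eps t^{-1}$. For general $k$, the last term in \eqref{PZ} is therefore $O(\eps R_k)$, and both claims follow from \eqref{ZP} and \eqref{PZ}.
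\end{proof}

We turn to the two parts of the stress.

\begin{prop}\label{Stress}
For $t\ge1$ and $|\gamma|\le N-4$,
\begin{align}
\label{Ydecay}
&\nm{Y^\gamma}{\infty}\lesssim R_{|\gamma|+4},\\
\label{Sdecay}
&\nm{\partial_t\sigma^\gamma}{2}\lesssim R_{|\gamma|+1},\qquad r^{3/2}|\sigma^\gamma|\lesssim tR_{|\gamma|+3}.
\end{align}
\end{prop}

\begin{proof}
Let $\psi=\nabla\Delta^{-1}v$. Applying $\nabla\Delta^{-1}$ to \eqref{Eqv} and using \eqref{Split}, \eqref{zb}, we find
\[
(1+\nu M)Y=H:=t^{-1}(S\psi-x\cdot\nabla\psi)-\nu\nabla(V+z)-\nabla\Delta^{-1}f.
\]
Let $j=|\gamma|$. We estimate $S\psi$ and $\nabla\Delta^{-1}f$ by \eqref{Sob}, the terms $x\cdot\nabla\psi$ and $\nabla V$ by \eqref{W1}, and $\nabla z$ by the Sobolev lemma. With Proposition \ref{Prod}, this yields
\[
\nm{H^\gamma}{\infty}\lesssim t^{-1}E_{j+4}^{1/2}+\|\nabla z\|_{j+2}+\|f\|_{j+1}\lesssim R_{j+4}.
\]
Now $(1+\nu M)Y^\gamma=H^\gamma+\nu\kappa\Delta Y^{<\gamma}$. The operator $(1+\nu M)^{-1}$ is convolution with a positive measure of mass $(1+\nu\lambda)^{-1}$, and
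\[
\nu\kappa\Delta(1+\nu M)^{-1}=(1+\nu\lambda)(1+\nu M)^{-1}-I.
\]
Both operators are uniformly bounded on $L^\infty$, so \eqref{Ydecay} follows by induction on $|\gamma|$.

Next, let $|\gamma|\le N-1$. Apply $\hZ^\gamma$ to \eqref{Eqsigma} and pair with $M\sigma^\gamma$. Since $\lambda\nm{u}{2}$ and $\kappa\nm{\Delta u}{2}$ are at most $\nm{Mu}{2}$, we obtain
\[
\nm{M\sigma^\gamma}{2}^2\lesssim\|F\|_{|\gamma|}^2+\sum_{|\beta|<|\gamma|}\nm{M\sigma^\beta}{2}^2+\Big|\frac{d}{dt}\big(\lambda\nm{\sigma^\gamma}{2}^2+\kappa\nm{\nabla\sigma^\gamma}{2}^2\big)\Big|.
\]
By \eqref{Scale}, the last term is $O(t^{-1}\cD_{|\gamma|+1})$. Induction gives $\nm{M\sigma^\gamma}{2}\lesssim R_{|\gamma|+1}$, and the equation then gives the same bound for $\partial_t\sigma^\gamma$. Hence
\[
\nm{r\partial_r\sigma^\gamma}{2}=\nm{S\sigma^\gamma-t\partial_t\sigma^\gamma}{2}\lesssim tR_{|\gamma|+1},
\]
and \eqref{W2} completes the proof.
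\end{proof}

\begin{corollary}\label{muCor}
For $t\ge1$ and $|\gamma|\le K$,
\begin{align}
\label{bdecay}
&\nm{b^\gamma}{\infty}+\nm{\nabla b^\gamma}{3}\lesssim\varrho\,t^{-2/3}\cE_{|\gamma|+7}^{1/2},\\
\label{vdecay}
&\nm{v^\gamma}{\infty}\lesssim t^{-2/3}\cE_{|\gamma|+7}^{1/2}.
\end{align}
For $0\le t<T$, the quantity \eqref{mu} satisfies $\mu\lesssim\eps\jb{t}^{-1}$.
\end{corollary}

\begin{proof}
By \eqref{zb}, \eqref{bDiss}, and \eqref{Ydecay},
\[
\nm{\nabla b^\gamma}{2}\lesssim\varrho\,t^{1/2}R_{|\gamma|+1},\qquad\nm{\nabla b^\gamma}{\infty}\lesssim\varrho^2R_{|\gamma|+6}.
\]
So \eqref{bdecay} follows from \eqref{Sob} and \eqref{Rdef}. By \eqref{W1}, \eqref{Sob}, and Proposition \ref{Prod}, we have $\nm{V^\gamma+z^\gamma}{\infty}\lesssim R_{|\gamma|+3}$. This gives \eqref{vdecay}, and also
\[
\nm{\nabla v}{\infty}\lesssim R_6,\qquad\nm{v}{\infty}\lesssim R_3+\varrho\,\cD_2^{1/2}.
\]
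Since $\varrho\|\nabla\tau\|_{H^2}\lesssim\cD_3^{1/2}$, the last two terms of \eqref{mu} are $O(\eps R_3+\cD_3)$. Proposition \ref{Stress} bounds $\nm{\nabla Y}{\infty}+\nm{\nabla\partial_t\sigma}{3}$ by $CR_5$. Finally, $t|\partial_t\tau|\le|S\tau|+r|\nabla\tau|\lesssim\eps$, by \eqref{W1}. Thus $\mu\lesssim\eps t^{-1}$ for $t\ge1$. For $t\le1$, the equations and the Sobolev lemma give $\mu\lesssim\eps$.
\end{proof}

\section{High Energy Estimates}

\begin{prop}\label{High}
Under the assumption \eqref{Boot}, $\cE_N(t)\lesssim E_N(0)\jb{t}^{C\eps}$.
\end{prop}

\begin{proof}
Let $|\alpha|\le N$. By Lemma \ref{Comm}, $(w,\theta)=U^\alpha$ solves \eqref{Lin1}, \eqref{Lin2}, with $w_1$ of the form $v^{<\alpha}$, with $\theta_1,\theta_2$ of the form $\tau^{<\alpha}$, and with
\[
f_1=\bP\big[v\cdot\nabla v^\alpha-\hZ^\alpha(v\cdot\nabla v)\big],\qquad F_1=\hZ^\alpha F+v\cdot\nabla\tau^\alpha-\cN(v^\alpha).
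\]
By \eqref{Leib} and \eqref{Chain}, these consist of products counted in $\cP_N$, together with products bounded by $|U^\beta||\nabla v|$, $|\beta|=N$. Proposition \ref{Prod} and Corollary \ref{muCor} show that
\[
\nm{f_1}{2}+\nm{F_1}{2}\lesssim\eps R_N.
\]
Since $R_NE_N^{1/2}\lesssim\jb{t}^{-1}E_N+\cD_N$, Proposition \ref{LinProp} gives
\[
e[U^\alpha]'+c\,d[U^\alpha]\lesssim\eps\jb{t}^{-1}E_N+\eps\cD_N+\cD_{|\alpha|-1}.
\]
Multiply by $\eta^{|\alpha|}$ and sum. For a small constant $\eta>0$, the terms $\cD_{|\alpha|-1}$ are absorbed on the left. With $\eta$ fixed, so is $\eps\cD_N$, if $\eps$ is small. The sum $\bar e=\sum\eta^{|\alpha|}e[U^\alpha]$ is comparable to $E_N$, and
\[
\bar e\,'+c'\cD_N\le C\eps\jb{t}^{-1}\bar e,
\]
with $c'>0$. We conclude by Gronwall's inequality.
\end{proof}

\section{Low Energy Estimates}\label{LowSec}

At order $K$ we can afford to lose derivatives, but we need an integrable rate of decay. We write $\eps_t=\eps\jb{t}^{C\eps}$, where $C$ may increase a finite number of times. By Proposition \ref{High} and \eqref{Rdef},
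\begin{equation}\label{Mid}
\cE_N^{1/2}\lesssim\eps_t,\qquad\cD_{N-1}^{1/2}\lesssim\eps_t\jb{t}^{-1/2},\qquad R_{N-1}\lesssim\eps_t\jb{t}^{-1}.
\end{equation}
The fields $z$ and $b$ are treated first, without any use of null structure.

\begin{lemma}\label{Fast}
Let $p=12/5$. For $t\ge1$,
\[
\|\cN(z+b)\|_K+\|F\|_{K,p}\lesssim\eps_t^2t^{-7/6}.
\]
\end{lemma}

\begin{proof}
Interpolation between $L^2$ and \eqref{Ydecay} gives $\|Y\|_{K+1,p}\lesssim\eps_tt^{-1/6}$. Hence, by \eqref{Vform} and \eqref{W1},
\[
\|\cN(V)\|_{K,p}\lesssim t^{-1}\|Y\|_{K+1,p}E_{K+4}^{1/2}\lesssim\eps_t^2t^{-7/6}.
\]
For $|\beta|\le K$, the norms of $\tau^\beta$ in $L^6\cap L^{12}$ and of $\nabla\tau^\beta$ in $L^2\cap L^p$ are $O(\|\nabla\tau\|_{K+1})$. So H\"older's inequality, \eqref{bdecay}, and \eqref{bDiss} give
\[
\|\cN(b)\|_K+\|\cN(b)\|_{K,p}\lesssim\eps_tt^{-2/3}\varrho\|\nabla\tau\|_{K+1}\lesssim\eps_t^2t^{-7/6}.
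\]
Next, $\nm{z^\beta}{12}\lesssim\nm{\nabla z^\beta}{p}$ and $\nm{\tau^\gamma}{\infty}+\nm{\nabla\tau^\gamma}{3}\lesssim E_{|\gamma|+2}^{1/2}$. Thus
\begin{equation}\label{Nz}
\|\cN(z)\|_{k,p}\lesssim\sum_{i+j\le k}\|\nabla z\|_{i,p}E_{j+2}^{1/2},\qquad k\le K.
\end{equation}
Since $\Pi$ is bounded on $L^p$, it follows from \eqref{zb} that
\[
\|\nabla z\|_{k,p}\lesssim\eps_tt^{-7/6}+\sum_{i+j\le k}\|\nabla z\|_{i,p}E_{j+2}^{1/2}.
\]
The terms with $j\le K-2$ are absorbed on the left, by \eqref{Boot}. Taking $k=1$, we get $\|\nabla z\|_{1,p}\lesssim\eps_tt^{-7/6}$. When $k=K$, the remaining terms have $i\le1$, and so $\|\nabla z\|_{K,p}\lesssim\eps_tt^{-7/6}$. With \eqref{Nz}, this bounds $F=\cN(V+z+b)$. Finally, since $1/p+1/12=1/2$,
\[
\|\cN(z)\|_K\lesssim\|\nabla z\|_{K,p}\|\nabla\tau\|_{K,p}\lesssim\eps_t^2t^{-7/6}.\qedhere
\]
\end{proof}

\begin{prop}\label{Low}
Under the assumption \eqref{Boot}, $\cE_K(t)\lesssim E_K(0)+\eps^3$.
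\end{prop}

\begin{proof}
Let $|\alpha|\le K$ and $Q=Y+\sigma$. Pair \eqref{Commv} with $v^\alpha$ and \eqref{Commtau} with $Q^\alpha$. The coupling terms cancel, because $\ip{\nabla v^\alpha+(\nabla v^\alpha)^\top}{Q^\alpha}=\ip{\nabla v^\alpha}{Y^\alpha}$. By the orthogonality of the decomposition \eqref{Decomp} and Young's inequality, we obtain
\begin{equation}\label{LowId}
\frac{d}{dt}\big(\nm{v^\alpha}{2}^2+\nm{Y^\alpha}{2}^2+\nm{\sigma^\alpha}{2}^2\big)+c\,d[U^\alpha]\lesssim|I(v)|+\cD_{|\alpha|-1},
\end{equation}
where $I$ is the linear functional
\[
I(u)=\ip{\hZ^\alpha\cN(u)}{Q^\alpha}-\ip{\hZ^\alpha(v\cdot\nabla u)}{v^\alpha}.
\]
It suffices to show that
\begin{equation}\label{Goal}
|I(v)|\lesssim\eps_t^3\jb{t}^{-7/6}.
\end{equation}
Indeed, for small $\eps$ the right-hand side has integral $O(\eps^3)$, and we can sum \eqref{LowId} with weights $\eta^{|\alpha|}$ as before.

For $t\le1$, \eqref{Goal} follows from Proposition \ref{Prod}. Let $t\ge1$. By Proposition \ref{Prod}, \eqref{bDiss}, and \eqref{Mid}, $\|\nabla(z+b)\|_K\lesssim\eps_tt^{-1/2}$. Together with \eqref{vdecay} and Lemma \ref{Fast}, this gives
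\[
|I(z+b)|\lesssim\eps_t^3t^{-7/6}.
\]

It remains to estimate $I(V)$. The right-hand side of \eqref{Vform} is $O(\eps_tt^{-2})$ in $L^\infty$, by \eqref{Ydecay}. Therefore, by \eqref{Leib},
\begin{equation}\label{IV}
|I(V)|\lesssim\eps_t^3t^{-2}+t^{-1}\sum_{|\beta|+|\gamma|\le K}\int_{\rr^3}r\,(J_1+J_2)\,dx,
\end{equation}
with
\begin{align*}
J_1&=|(Y^\beta\omega)\cdot\nabla\tau^\gamma|\,|Q^\alpha|+|v^\beta\cdot\nabla Y^\gamma|\,|v^\alpha|,\\
J_2&=|(Z^\beta B(\tau))\partial_rY^\gamma:Q^\alpha|.
\end{align*}
Put
\[
\mathbf Y=\sum_{|\beta|\le K+1}|Y^\beta|,\qquad\mathbf U=\sum_{|\beta|\le K+1}\big(|v^\beta|+|Y^\beta|+|\sigma^\beta|\big).
\]
We claim that
\begin{equation}\label{Null}
J_1+J_2\lesssim\eps_t\,r^{-3/2}\,\mathbf Y\,\mathbf U.
\end{equation}
By \eqref{Sdecay} and \eqref{Mid}, $|\sigma^\gamma|\lesssim\eps_tr^{-3/2}$ for $|\gamma|\le K+1$. So every product which contains both a factor of $\sigma$ and a factor of $Y$ obeys this bound.

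In $J_1$, we are left with the expressions $u\cdot\nabla Y^\gamma$, where $u=Y^\beta\omega$ or $u=v^\beta$. In both cases, Lemma \ref{Weighted} gives $|\omega\cdot u|+r^{-1}|u|\lesssim\eps_tr^{-3/2}$. By \eqref{Grad}, $|u\cdot\nabla Y^\gamma|\lesssim\eps_tr^{-3/2}\mathbf Y$, as required.

For $J_2$, let $B_1$ be the linear part of $B$ at $\tau=0$. Isotropy implies that $Z^\beta B_1(\tau)=B_1(\tau^\beta)$. By the chain rule and \eqref{W1},
\[
Z^\beta B(\tau)=B_1(\tau^\beta)+O(\eps_t^2\jb{r}^{-2}).
\]
The error is consistent with \eqref{Null}. After removing the terms with $\sigma$, we are left with
\[
B_1\big(Y^\beta+(Y^\beta)^\top\big)\partial_rY^\gamma:Y^\alpha.
\]
Apply \eqref{Shear} to $Y^\beta$, to $Y^\alpha$, and to each $\partial_kY^\gamma$ in $\partial_rY^\gamma=\omega_k\partial_kY^\gamma$. Up to an error $O(\eps_tr^{-3/2}\mathbf Y^2)$, we obtain
\[
B_1(c_1\otimes\omega+\omega\otimes c_1)(c_2\otimes\omega):(c_3\otimes\omega),\qquad c_j\cdot\omega=0.
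\]
By \eqref{Iso}, this number is unchanged when its three arguments are conjugated by the rotation $2\omega\otimes\omega-I$. That rotation reverses the sign of each argument, and so the number is zero. This proves \eqref{Null}.

Splitting at $r=t^{2/3}$ and using \eqref{Ydecay}, we have
\[
\nm{r^{-1/2}\mathbf Y}{2}\lesssim t^{2/3}\nm{\mathbf Y}{\infty}+t^{-1/3}\nm{\mathbf Y}{2}\lesssim\eps_tt^{-1/3}.
\]
Now \eqref{IV} and \eqref{Null} give $|I(V)|\lesssim\eps_t^3t^{-4/3}$, and \eqref{Goal} follows.
\end{proof}

\section{Proofs of the Main Results}\label{EndSec}

\begin{proof}[Proof of Theorem \ref{Main}]
We may assume $\eps_0>0$. Suppose first that $\nu,\kappa>0$ and that the data lie in $\bigcap_kX^k$, with $\|U(0)\|_N\le2\eps_0$. Let $U$ be the regular solution of Lemma \ref{Local}, and take $\eps=C_0\eps_0$ with $C_0>2$. Then \eqref{Boot} holds for a short time. As long as it holds, Proposition \ref{Low} gives
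\[
\cE_K\le C(\eps_0^2+\eps^3)\le\eps^2/2,
\]
provided that $C_0$ is large and $\eps_*$ is then small. By continuity, \eqref{Boot} holds on $[0,T^*)$, and hence $T^*=\infty$. The estimates \eqref{Bounds} and \eqref{Decay} follow from Proposition \ref{High}, \eqref{Ydecay}, and Corollary \ref{muCor}. By Lemma \ref{Fast}, and the Sobolev lemma for $t\le1$, we also have
\begin{equation}\label{Fint}
\|F(t)\|_{W^{2,12/5}}\lesssim\eps_0^2\jb{t}^{-8/7}.
\end{equation}

Next we compare solutions. Let $U$ be a solution with the regularity and bounds stated in the theorem. Let $U'\in C([0,T];H^3)$ be any solution, with parameters $\nu',\lambda',\kappa'$ and $M'=\lambda'-\kappa'\Delta$. Then $(w,\theta)=U'-U$ satisfies \eqref{Lin1}, \eqref{Lin2} with $w_1=0$, $\theta_1=\theta_2=0$, and
\begin{align*}
f_1&=-\bP(w\cdot\nabla v')+(\nu'-\nu)\Delta v',\\
F_1&=(B(\tau')-B(\tau))\nabla v'-w\cdot\nabla\theta+(M-M')\tau'.
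\end{align*}
The functions $\tau'$, $\nabla v'$, $\nabla\theta$, and $\mu$ are bounded on $[0,T]$. So Proposition \ref{LinProp} gives
\begin{equation}\label{Diff}
\sup_{[0,T]}\nm{U'-U}{2}\le C_T\big(\nm{U'(0)-U(0)}{2}+|\nu'-\nu|+|\lambda'-\lambda|+|\kappa'-\kappa|\big),
\end{equation}
where $C_T$ depends on $T$ and on a bound for $U'$ in $C([0,T];H^3)$. This proves uniqueness.

For general data and parameters, let $U_n$ be the solution with data $U_{0,n}$ from Lemma \ref{Local} and parameters $\max\{\nu,1/n\}$, $\lambda$, $\max\{\kappa,1/n\}$. By \eqref{Diff}, \eqref{Bounds}, and interpolation, $U_n$ is a Cauchy sequence in $C([0,T];H^{N-1})$ for every $T$. The limit solves the system, lies in $C^1([0,\infty);H^{N-3})$, and inherits \eqref{Bounds}, \eqref{Decay}, and \eqref{Fint}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Limit}]
Convergence on $[0,T]$ follows from \eqref{Diff}, \eqref{Bounds}, and interpolation. For $t\ge T$, \eqref{Decay} gives $\|v_n-v\|_{W^{1,\infty}}\lesssim\eps_0\jb{T}^{-2/3}$, uniformly in $n$.
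\end{proof}

\begin{proof}[Proof of Corollary \ref{Residual}]
Here $M=0$. Since $\Pi$ is bounded on $W^{2,12/5}\subset L^\infty$, \eqref{Eqsigma} and \eqref{Fint} give $\nm{\partial_t\sigma}{\infty}\lesssim\eps_0^2\jb{t}^{-8/7}$. Thus $\sigma(t)$ has a uniform limit $\tau_\infty$, and $\nm{\sigma(t)-\tau_\infty}{\infty}\lesssim\eps_0^2\jb{t}^{-1/7}$ for $t\ge0$. By \eqref{Bounds}, the convergence also holds weakly in $L^2$, so $\Pi\tau_\infty=0$. The difference $\tau-\sigma=Y+Y^\top$ is controlled by \eqref{Decay}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{An} S.~B. Angenent, \emph{Nonlinear analytic semiflows}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{115} (1990), 91--107.

\bibitem{Be} B.~Bernstein, \emph{Hypo-elasticity and elasticity}, Arch. Rational Mech. Anal. \textbf{6} (1960), 89--104.

\bibitem{BFKK} I.~B. Bernstein, E.~A. Frieman, M.~D. Kruskal, and R.~M. Kulsrud, \emph{An energy principle for hydromagnetic stability problems}, Proc. Roy. Soc. London Ser. A \textbf{244} (1958), 17--40.

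\bibitem{CLLM} Y.~Cai, Z.~Lei, F.~Lin, and N.~Masmoudi, \emph{Vanishing viscosity limit for incompressible viscoelasticity in two dimensions}, Comm. Pure Appl. Math. \textbf{72} (2019), 2063--2120.

\bibitem{Ca} A.~P. Calder\'on, \emph{Commutators of singular integral operators}, Proc. Nat. Acad. Sci. U.S.A. \textbf{53} (1965), 1092--1099.

\bibitem{CM} J.-Y. Chemin and N.~Masmoudi, \emph{About lifespan of regular solutions of equations related to viscoelastic fluids}, SIAM J. Math. Anal. \textbf{33} (2001), 84--112.

\bibitem{CLYY} X.~Cheng, Z.~Luo, Z.~Yang, and C.~Yuan, \emph{Global well-posedness and uniform-in-time vanishing damping limit for the inviscid Oldroyd-B model}, arXiv:2410.09340.

\bibitem{CWZZ} P.~Constantin, J.~Wu, J.~Zhao, and Y.~Zhu, \emph{High Reynolds number and high Weissenberg number Oldroyd-B model with dissipation}, J. Evol. Equ. \textbf{21} (2021), 2787--2806.

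\bibitem{Eb} D.~G. Ebin, \emph{Global solutions of the equations of elastodynamics of incompressible neo-Hookean materials}, Proc. Nat. Acad. Sci. U.S.A. \textbf{90} (1993), 3802--3805.

\bibitem{EL} T.~M. Elgindi and J.~Liu, \emph{Global wellposedness to the generalized Oldroyd type models in $\rr^3$}, J. Differential Equations \textbf{259} (2015), 1958--1966.

\bibitem{ER} T.~M. Elgindi and F.~Rousset, \emph{Global regularity for some Oldroyd-B type models}, Comm. Pure Appl. Math. \textbf{68} (2015), 2005--2021.

\bibitem{GS} C.~Guillop\'e and J.-C. Saut, \emph{Existence results for the flow of viscoelastic fluids with a differential constitutive law}, Nonlinear Anal. \textbf{15} (1990), 849--869.

\bibitem{JS} M.~W. Johnson and D.~Segalman, \emph{A model for viscoelastic fluid behavior which allows non-affine deformation}, J. Non-Newtonian Fluid Mech. \textbf{2} (1977), 255--270.

\bibitem{JKS} B.~Jonov, P.~Kessenich, and T.~C. Sideris, \emph{Global existence of small displacement solutions for Hookean incompressible viscoelasticity in 3D}, arXiv:2106.16071.

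\bibitem{Ke} P.~Kessenich, \emph{Global existence with small initial data for three-dimensional incompressible isotropic viscoelastic materials}, arXiv:0903.2824.

\bibitem{KS} S.~Klainerman and T.~C. Sideris, \emph{On almost global existence for nonrelativistic wave equations in 3D}, Comm. Pure Appl. Math. \textbf{49} (1996), 307--321.

\bibitem{Lei} Z.~Lei, \emph{Global well-posedness of incompressible elastodynamics in two dimensions}, Comm. Pure Appl. Math. \textbf{69} (2016), 2072--2106.

\bibitem{LM} P.-L. Lions and N.~Masmoudi, \emph{Global solutions for some Oldroyd models of non-Newtonian flows}, Chinese Ann. Math. Ser. B \textbf{21} (2000), 131--146.

\bibitem{LLY} Y.~Lu, C.~Liang, and Z.~Yin, \emph{Global well-posedness for the 3-D inviscid Oldroyd-B model with fractional stress diffusion}, arXiv:2610.21473.

\bibitem{Re} M.~Renardy, \emph{Local existence of solutions of the Dirichlet initial-boundary value problem for incompressible hypoelastic materials}, SIAM J. Math. Anal. \textbf{21} (1990), 1369--1385.

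\bibitem{ST1} T.~C. Sideris and B.~Thomases, \emph{Global existence for three-dimensional incompressible isotropic elastodynamics via the incompressible limit}, Comm. Pure Appl. Math. \textbf{58} (2005), 750--788.

\bibitem{ST2} T.~C. Sideris and B.~Thomases, \emph{Global existence for three-dimensional incompressible isotropic elastodynamics}, Comm. Pure Appl. Math. \textbf{60} (2007), 1707--1730.

\bibitem{Tr} C.~Truesdell, \emph{Hypo-elasticity}, J. Rational Mech. Anal. \textbf{4} (1955), 83--133.

\bibitem{Zhu} Y.~Zhu, \emph{Global small solutions of 3D incompressible Oldroyd-B model without damping mechanism}, J. Funct. Anal. \textbf{274} (2018), 2039--2060.

\bibitem{Zi} R.~Zi, \emph{Vanishing viscosity limit of the 3D incompressible Oldroyd-B model}, Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire \textbf{38} (2021), 1841--1867.

\end{thebibliography}

\end{document}
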